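\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=\textnormal{(\roman*)},leftmargin=2.6em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\NE}{\mathsf{NE}}\newcommand{\NEXP}{\mathsf{NEXP}}

\title{\bfseries Which functions are Tur\'an numbers?\\
Exact universality for a single forbidden graph or hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

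\begin{document}
\maketitle

\begin{abstract}
Tur\'an's problem asks for the function $\ex(n,F)$. We determine which functions occur, up to the addition of a quasi-polynomial. An integer function $f$ satisfies $\ex(n,F)=Q(n)+f(n)$ for a single hypergraph $F$, a quasi-polynomial $Q$, and all large $n$ if and only if $f$ is polynomially bounded and the inequalities $j\le f(n)$ have certificates that can be checked in time polynomial in $n$.

Universality already occurs for ordinary graphs. A set $S$ of positive integers lies in the nondeterministic exponential time class $\NE$ if and only if there are a single graph $H$ and polynomials $p,q$ with $\ex(p(n),H)=q(n)+\mathbf 1_S(n)$ for all large $n$. Consequently, there is a fixed graph $H$ for which deciding $\ex(n,H)\ge j$ is $\NEXP$-complete, and for which $\ex(n,H)$ cannot be computed in time $n^{\varepsilon}$ for some $\varepsilon>0$. Deciding whether an exact formula holds for all large $n$ is $\Sigma^0_2$-complete. Upper bounds on the Tur\'an numbers of every fixed graph have short certificates if and only if Asser's problem on first-order spectra has a positive answer.

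The main tool replaces finitely many forbidden configurations by one, with no error term. It shows, for example, that the Tur\'an function of every finite family of $s$-graphs is the exact excess over a Tur\'an hypergraph in the Tur\'an function of a single $(s+2)$-graph.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
An $r$-graph is a finite hypergraph whose edges all have $r$ vertices. We write $v(G)$ and $|G|$ for its numbers of vertices and edges. The \emph{Tur\'an number} $\ex(n,\cF)$ is the maximum of $|G|$ over the $n$-vertex $r$-graphs containing no member of $\cF$, and $\ex(n,F)$ abbreviates $\ex(n,\{F\})$. Every forbidden hypergraph has at least one edge. Let $t_r(n,k)$ be the number of edges of the balanced complete $k$-partite $r$-graph on $n$ vertices.

Tur\'an~\cite{Turan} proved that $\ex(n,K_{k+1})=t_2(n,k)$. For an arbitrary nonbipartite graph, the main term is given by the Erd\H os--Stone--Simonovits theorem~\cite{ES,ESim}, and Simonovits's stability method~\cite{Sim68,Sim74} often yields the exact value for large $n$. The method extends to some hypergraphs, such as the expanded cliques of Mubayi~\cite{Mubayi} and Pikhurko~\cite{Pik13}. The answers obtained in this way are typically \emph{quasi-polynomials}, that is, integer functions that agree with a polynomial on each residue class modulo some integer.

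The inverse problem asks which answers are possible. It has mostly been studied through a single real parameter. The possible Tur\'an densities were investigated by Pikhurko~\cite{Pik14} and by Liu and Pikhurko~\cite{LP}, and the rational exponents conjecture for bipartite graphs has recently been proved~\cite{CJJ}. Li and Liu~\cite{LL} showed that it is undecidable whether the Tur\'an density of a single $3$-graph equals a certain fixed rational number. They also characterized the densities of computably enumerable families among all Tur\'an densities. Their undecidability theorem has no analogue for the densities of graphs, which depend only on the chromatic number.

We study the function $n\mapsto\ex(n,F)$ itself, and address three questions.
\begin{enumerate}
\item Which functions can arise from a single forbidden hypergraph?
\item Does the Tur\'an number of every fixed graph have a formula, even in the weak sense of a fast algorithm?
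\item How hard is it to recognize that a proposed formula is correct for all large $n$?
\end{enumerate}

There is one evident restriction. A lower bound $\ex(n,F)\ge j$ is certified by an $F$-free hypergraph, which can be checked in time polynomial in $n$. Call a function $f\colon\mathbb N\to\mathbb Z$ \emph{certifiable} if there is a constant $c$ such that $|f(n)|\le n^c$ for all $n\ge2$, and a nondeterministic Turing machine which, given $n$ and an integer $j$ with $|j|\le n^c$, runs in time polynomial in $n$ and can accept exactly when $j\le f(n)$. This property is preserved by adding a quasi-polynomial and by changing finitely many values. Our first theorem says that, modulo quasi-polynomials, there is no other restriction.

\begin{theorem}\label{thm:main}
For a function $f\colon\mathbb N\to\mathbb Z$, the following statements are equivalent.
\begin{enumerate}
\item The function $f$ is certifiable.
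\item There are a finite family $\cL$ of hypergraphs of a common uniformity and an integer-valued polynomial $P$ such that $\ex(n,\cL)=P(n)+f(n)$ for all large $n$.
\item There are a single uniform hypergraph $F$ and a quasi-polynomial $Q$ such that $\ex(n,F)=Q(n)+f(n)$ for all large $n$.
\end{enumerate}
The objects in \textup{(ii)} and \textup{(iii)} can be computed from a machine for $f$ and the exponents in its polynomial bounds.
\end{theorem}

For instance, $\ex(n,F)-Q(n)$ can be the $n$th prime, the M\"obius function, $\lfloor n^{\pi}\rfloor$, or $\lfloor\log_2\log_2 n\rfloor$, exactly and for every large $n$.

We next turn to graphs. Let $\NE$ be the class of sets $S\subseteq\mathbb N$ accepted nondeterministically in time polynomial in $n$, and hence exponential in the length of the binary input. Thus $S\in\NE$ exactly when $\mathbf 1_S$ is certifiable. By the theorem of Jones and Selman~\cite{JS} (see also Fagin~\cite{Fagin}), these are the \emph{first-order spectra}, the sets of orders of the finite models of a first-order sentence. Every spectrum can be read from the Tur\'an function of one graph.

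\begin{theorem}\label{thm:graph}
A set $S\subseteq\mathbb N$ belongs to $\NE$ if and only if there are a graph $H$ and integer-valued polynomials $p,q$ such that
\[
 \ex(p(n),H)=q(n)+\mathbf 1_S(n)\qquad\text{for all large }n.
\]
The graph and the polynomials can be computed from a machine for $S$ and the exponent in its time bound.
\end{theorem}

This settles the second and third questions. Following Wilf~\cite{Wilf}, one may regard a formula as an efficient algorithm. A quasi-polynomial, for example, is evaluated in time polynomial in $\log n$.

\begin{theorem}\label{thm:consequences}
The following statements hold, with integers written in binary.
\begin{enumerate}
\item There are a graph $H$ and $\varepsilon>0$ such that deciding $\ex(n,H)\ge j$ is $\NEXP$-complete, and no algorithm computes $\ex(n,H)$ in time $O(n^\varepsilon)$.
\item Given a graph $H$ and polynomials $p,q$, deciding whether $\ex(p(n),H)=q(n)$ for all large $n$ is $\Sigma^0_2$-complete. So is deciding whether $\ex(n,F)=Q(n)$ for all large $n$, given a hypergraph $F$ and a quasi-polynomial $Q$. In neither case is there an algorithm which, on every true instance, outputs a threshold beyond which the formula holds.
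\item For every consistent computably axiomatized extension of ZFC, some true formula of each kind in \textup{(ii)} is independent of that theory.
\item The class $\NE$ is closed under complementation if and only if, for every fixed graph $H$, the inequalities $\ex(n,H)\le j$ have certificates checkable in time polynomial in $n$.
\end{enumerate}
\end{theorem}

Part (i) is unconditional. By part (ii), exact formulas lie strictly higher in the arithmetical hierarchy than exact densities, whose equality problem is $\Pi^0_1$-complete~\cite{LL}. The condition in part (iv) is Asser's problem~\cite{Asser} of whether the complement of a spectrum is a spectrum.

Both characterizations require a passage from a finite family to one forbidden object, and this passage must not change the count by even one edge. For hypergraphs it takes the following general form.

\begin{theorem}\label{thm:link}
From any finite family $\cL$ of $s$-graphs, $s\ge2$, one can compute an integer $k$ and a single $(s+2)$-graph $F$ such that
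\[
 \ex(n,F)=t_{s+2}(n,k)+\ex(n-2,\cL)\qquad\text{for all large }n.
\]
\end{theorem}

We note the limits of these results. The prescribed function appears as a lower-order term, so we obtain no new Tur\'an densities. In Theorem~\ref{thm:main} the uniformity depends on $f$. For graphs we realize only indicator functions, and only along a polynomial subsequence.

\paragraph{Proof outline.}
Suppose that the extremal hypergraphs are close to a complete $k$-partite one. Their parts then give a $k$-coloring of any embedded graph. We attach the configurations to be excluded to a selector graph, every proper $k$-coloring of which puts at least one configuration in a forbidden position. Conversely, any one configuration can be selected while all the others are placed across the parts, where they are abundant. The resulting single hypergraph therefore appears exactly when one of the configurations does. This may be viewed as a way of prescribing Simonovits's decomposition family~\cite{Sim74} with one forbidden object. The selector comes from the product coloring theorem of Greenwell and Lov\'asz~\cite{GL}, and is a simple relative of M\"uller's extension theorem~\cite{Muller}.

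For Theorem~\ref{thm:main}, we write a nondeterministic computation on a structure whose relations are families of sets. Maximizing a score forces a Hamilton path through the structure, which supplies the order needed by the computation. As in~\cite{LL}, relations are represented by edges through a bounded set of roots. We record the isomorphism type of every small substructure. This record is so redundant that suppressing a single fact costs more edges than the entire score.

For Theorem~\ref{thm:graph}, we encode a tiling of a torus by a $4$-regular graph. A clock fixes the area of the torus, and an aperiodic layer excludes tori without a clock, an idea used by Jeandel and Vanier~\cite{JV} to study periods of tilings. A regular graph of the prescribed order is allowed exactly when the computation accepts. Otherwise precisely one edge is lost.

Section~\ref{sec:single} proves the transfer to a single forbidden object and Theorem~\ref{thm:link}. Sections~\ref{sec:family} and~\ref{sec:graph} prove Theorems~\ref{thm:main} and~\ref{thm:graph}. Section~\ref{sec:consequences} derives Theorem~\ref{thm:consequences}.

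\section{From colored obstructions to one forbidden hypergraph}\label{sec:single}
Fix $r\ge2$. A \emph{$k$-coloring} of an $r$-graph is an arbitrary map from its vertices to $[k]$. A set is \emph{rainbow} if its vertices have distinct colors. A $k$-colored $r$-graph on $n$ vertices has at most $t_r(n,k)$ rainbow edges.

An \emph{obstruction} is a triple $(J,T,\cP)$, where $J$ is an $r$-graph, $T\subseteq V(J)$ is a set of \emph{terminals}, and $\cP$ is a partition of $T$. A coloring of $T$ \emph{matches} $\cP$ if its nonempty color classes are the blocks of $\cP$. A colored $r$-graph \emph{contains} the obstruction if it contains a copy of $J$ whose terminal colors match $\cP$.

A pair of vertices is \emph{solid} if it is an edge, when $r=2$, or the intersection of two edges, when $r\ge3$. For $r\ge3$, a \emph{bow tie} is an obstruction formed by two edges meeting in exactly one vertex $v$. Its terminals are two vertices other than $v$ from each edge, and each of these two pairs lies within a block. There are two bow ties, with one and two blocks respectively. There are none for $r=2$.

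A finite nonempty set $\cO$ of obstructions is \emph{$D$-sparse} if it contains the bow ties and, in every colored $r$-graph avoiding $\cO$, each vertex lies in at most $D$ monochromatic solid pairs. Let $M_k(n,\cO)$ be the largest number of edges in an $n$-vertex $k$-colored $r$-graph avoiding $\cO$.

\begin{theorem}\label{thm:transfer}
From $D$ and a $D$-sparse set $\cO$, one can compute an integer $k\ge r$ and an $r$-graph $F$ with the following property. If $M_k(n,\cO)-t_r(n,k)$ is nonnegative and nondecreasing for large $n$, then $\ex(n,F)=M_k(n,\cO)$ for all large $n$.
\end{theorem}

\subsection{A selector graph and a stability lemma}

\begin{lemma}\label{lem:selector}
Let $k\ge3$, let $T$ be a finite set, and let $\cC$ be a nonempty set of maps $T\to[k]$ closed under permutations of the colors. One can construct a graph $\Sigma$ with $T\subseteq V(\Sigma)$ such that the following statements hold.
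\begin{enumerate}
\item The set $T$ is independent, and every vertex has at most one neighbor in $T$.
\item A map $T\to[k]$ extends to a proper $k$-coloring of $\Sigma$ if and only if it belongs to $\cC$.
\item Every map $T\to[k+1]$ extends to a proper $(k+1)$-coloring of $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the graph on $[k]^{\cC}$ in which two vectors are adjacent when they differ in every coordinate. Greenwell and Lov\'asz~\cite{GL} proved that, for $k\ge3$, every proper $k$-coloring of this graph is a coordinate projection followed by a permutation of the colors. For each $v\in T$, add $v$ as a new vertex, together with a new clique of order $k-1$ joined completely to $v$ and to the vector $(\gamma(v))_{\gamma\in\cC}$.

Part (i) is immediate. A proper $k$-coloring gives $v$ the color of its vector, and any proper $k$-coloring of $[k]^\cC$ extends in this way. This proves (ii). With $k+1$ colors, at least $k-1$ colors remain for each new clique, whatever the colors of its two outside neighbors. This proves (iii).
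\end{proof}

Let $h\ge r$ and $k\ge\max\{3,h\}$ satisfy
\begin{equation}\label{eq:k}
 \frac{k(k-1)\cdots(k-r+1)}{k^r}>1-\binom hr^{-1}.
\end{equation}
Let $\cE$ be the finite family of $r$-graphs obtained by taking a \emph{core} of $k+1$ vertices, placing the complete $r$-graph $K_h^{(r)}$ on $h$ of them, and adding, for every core pair, one edge containing that pair. These edges may overlap arbitrarily.

We use the following case of the stability theorem of Brandt, Irwin and Jiang~\cite{BIJ}; see also~\cite{LMR}. If the Lagrangian density of $K_h^{(r)}$ is less than the left side of \eqref{eq:k}, then every $n$-vertex $\cE$-free $r$-graph with at least $t_r(n,k)-o(n^r)$ edges can be made $k$-partite by deleting $o(n^r)$ edges. The Lagrangian density of a clique equals its Tur\'an density, which by averaging is at most the right side of \eqref{eq:k}. The hypothesis therefore holds. For $r=2$, this is the Erd\H os--Simonovits stability theorem~\cite{Sim68}.

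\begin{lemma}\label{lem:stability}
Suppose that $F$ has a homomorphism to every member of $\cE$. Every $F$-free $r$-graph with $n$ vertices and at least $t_r(n,k)$ edges has a partition into parts $V_1,\ldots,V_k$ of size $n/k+o(n)$ such that all but $o(n^r)$ of the rainbow $r$-sets are edges.
\end{lemma}
\begin{proof}
A fixed blowup of each $E\in\cE$ contains $F$. By Erd\H os's theorem on complete partite hypergraphs~\cite{Erdos}, the host has $o(n^{v(E)})$ copies of $E$. The hypergraph removal lemma~\cite{Gowers,NRS,RS} makes it $\cE$-free by deleting $o(n^r)$ edges. The stability theorem then gives a partition with at least $t_r(n,k)-o(n^r)$ rainbow edges. The number of rainbow $r$-sets is at most $t_r(n,k)$, and is asymptotic to this bound only for asymptotically equal parts. Both assertions follow.
\end{proof}

\subsection{The forbidden hypergraph}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
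List the obstructions as $(J_j,T_j,\cP_j)$, on pairwise disjoint vertex sets. Choose $h\ge r$ at least as large as every $v(J_j)$, and then $k\ge\max\{3,h\}$ satisfying \eqref{eq:k}. Write $t(n)=t_r(n,k)$ and $M(n)=M_k(n,\cO)$.

Let $T=\bigcup_jT_j$, and let $\cC$ consist of the maps $T\to[k]$ whose restriction to some $T_j$ matches $\cP_j$. Take the graph $\Sigma$ of Lemma~\ref{lem:selector}, meeting the $J_j$ only in $T$. Form $\Sigma^*$ by replacing each vertex outside $T$ by $Dv(\Sigma)+1$ nonadjacent copies with the same neighborhood. If $r\ge3$, replace each edge of $\Sigma^*$ by two $r$-edges containing it, each with $r-2$ new vertices. If $r=2$, keep the edges of $\Sigma^*$. Let $F$ be the union of this $r$-graph and all the $J_j$.

The $r$-graph $F$ has a homomorphism to every $E\in\cE$. Map each $J_j$ injectively into $K_h^{(r)}$. By Lemma~\ref{lem:selector}(iii), the resulting map from $T$ to the core extends to a proper coloring of $\Sigma^*$ by core vertices. Each edge of $\Sigma^*$ is sent to a pair lying in an edge of $E$, whose other vertices receive the new vertices.

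\begin{claim}\label{clm:lower}
An $r$-graph with a $k$-coloring avoiding $\cO$ is $F$-free.
\end{claim}
\begin{proof}
In a copy of $F$, every edge of $\Sigma^*$ is a solid pair. Choose one copy of each vertex of $V(\Sigma)\setminus T$ in turn, so that it forms no monochromatic solid pair with a terminal or with an earlier choice. At most $Dv(\Sigma)$ vertices are excluded at each step, so this is possible. Since $T$ is independent, we obtain a properly colored copy of $\Sigma$. By Lemma~\ref{lem:selector}(ii), the colors on some $T_j$ match $\cP_j$. The copy of $J_j$ is then an occurrence of that obstruction, a contradiction.
\end{proof}

\begin{claim}\label{clm:upper}
For large $n$, every $n$-vertex $F$-free $r$-graph $G$ with $|G|\ge t(n)$ and minimum degree at least $t(n)-t(n-1)$ has a $k$-coloring avoiding $\cO$.
\end{claim}
\begin{proof}
Take the partition $V_1,\ldots,V_k$ of Lemma~\ref{lem:stability}. Call a pair \emph{heavy} if, for every set of at most $v(F)$ other vertices, some edge contains the pair and avoids that set. A pair that is not heavy lies in $O(n^{r-3})$ edges if $r\ge3$, and in none if $r=2$. Hence all but $o(n^2)$ of the pairs meeting two different parts are heavy.

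Put $\eta=k^{1-r}/3$. A color $i$ is \emph{available} at a vertex $v$ if $v$ has at least $\eta n$ heavy neighbors in every part other than $V_i$. We first prove the following statement.
\begin{enumerate}[label=$(*)$]
\item There is no copy of any $J_j$ in $G$ whose terminals can be assigned available colors matching $\cP_j$.
\end{enumerate}
Suppose that there is one. Color the vertices of each other $J_i$ with distinct colors, which is possible because $k\ge h$. Together with the assigned colors on $T_j$, this gives a member of $\cC$. Extend it to a proper $k$-coloring of $\Sigma^*$.

Keep the given copy of $J_j$, and embed all remaining vertices of $\Sigma^*$ and of the other obstructions independently at random. A vertex of color $i$ adjacent in $\Sigma^*$ to a terminal $v\in T_j$ is sent to a uniform heavy neighbor of $v$ in $V_i$. This terminal is unique by Lemma~\ref{lem:selector}(i), and its available color differs from $i$. Any other vertex of color $i$ is sent to a uniform vertex of $V_i$. Each choice is uniform on a set of size at least $\eta n$. With probability $1-o(1)$, the whole map is injective, every edge of $\Sigma^*$ becomes a heavy pair, and every edge of the other obstructions becomes an edge of $G$. The heavy pairs can then be extended greedily to a copy of $F$. This contradiction proves $(*)$.

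We next show that every vertex has an available color. Let $U$ be the set of vertices at which the color of their own part is available. Since $\eta<1/k$, we have $|U|=n-o(n)$. Fix any vertex $v$, and consider the edges through $v$ that contain two other vertices from one set $U\cap V_i$. By $(*)$ for the bow ties, any two such edges share a vertex besides $v$. There are consequently $O(n^{r-2})$ of them. Moreover, only $o(n^{r-1})$ edges through $v$ contain another vertex that lies outside $U$ or is not a heavy neighbor of $v$.

If no color is available at $v$, then two parts each contain fewer than $\eta n$ heavy neighbors of $v$. The preceding estimates give
\[
 \deg(v)\le\left(\binom{k-2}{r-1}k^{1-r}+2\eta+o(1)\right)n^{r-1}.
\]
On the other hand, $t(n)-t(n-1)=\bigl(\binom{k-1}{r-1}k^{1-r}+o(1)\bigr)n^{r-1}$. The two binomial coefficients differ by at least $1$, so the degree condition is violated. We can therefore give every vertex an available color, and this coloring avoids $\cO$ by $(*)$.
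\end{proof}

Claim~\ref{clm:lower} gives $\ex(n,F)\ge M(n)\ge t(n)$. Let $G$ be an extremal $F$-free $r$-graph on $n$ vertices. While the current $r$-graph, of order $m$, has a vertex of degree less than $t(m)-t(m-1)$, delete such a vertex. Each deletion raises the excess over $t(m)$ by at least $1$. The final $r$-graph $G'$, of order $n'$, thus satisfies $n-n'\le|G'|\le\binom{n'}r$, so $n'\to\infty$ as $n\to\infty$. By Claim~\ref{clm:upper} and the monotonicity assumption,
\[
 |G|-t(n)\le|G'|-t(n')\le M(n')-t(n')\le M(n)-t(n).\qedhere
\]
\end{proof}

\subsection{Two exact identities}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Deleting isolated vertices from the members of $\cL$ does not change $\ex(n,\cL)$ for large $n$. We may therefore assume that there are none, so that $\ex(n,\cL)$ is nondecreasing. Put $r=s+2$, and let $\cO$ consist of the following obstructions.
\begin{enumerate}[label=(\alph*)]
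\item The bow ties.
\item Every $(J,V(J),\cP)$ in which $J$ is a nonempty union of at most $\binom r2+1$ edges, each edge contains a pair within a block, and no such pair lies in all the edges.
\item For each $L\in\cL$, the $r$-graph $\{\{x,y\}\cup e:e\in L\}$, where $x,y$ are new vertices, with the single terminal block $\{x,y\}$.
\end{enumerate}

Suppose that a colored $r$-graph avoids $\cO$ and has a nonrainbow edge $e$. Some monochromatic pair $\{x,y\}\subseteq e$ lies in every nonrainbow edge. Otherwise $e$, together with one nonrainbow edge missing each of its monochromatic pairs, would form an obstruction in (b). In particular, no other monochromatic pair is solid, so $\cO$ is $1$-sparse. By (c), the link of $\{x,y\}$ is $\cL$-free. Hence
\[
 M_k(n,\cO)\le t_r(n,k)+\ex(n-2,\cL).
\]

For the reverse inequality, let $n>k$ and take the balanced complete $k$-partite $r$-graph with its natural coloring. Choose $x,y$ in one part and an extremal $\cL$-free $s$-graph $L_0$ on the other $n-2$ vertices. Add the edges $\{x,y\}\cup e$ for $e\in L_0$. Every nonrainbow edge contains $x$ and $y$, so (a) and (b) are avoided. If $\{u,v\}$ is any monochromatic pair, all edges containing it also contain $x,y$. A permutation of $\{u,v\}\cup\{x,y\}$ taking $\{u,v\}$ to $\{x,y\}$ therefore embeds the link of $\{u,v\}$ in $L_0$. Thus (c) is avoided as well, and Theorem~\ref{thm:transfer} applies.
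\end{proof}

For graphs, we place the given family inside one part.

\begin{corollary}\label{cor:graphtransfer}
Let $\cF$ be a finite family of graphs without isolated vertices that includes a star. One can compute $k$ and a graph $H$ such that, for all large $n$,
\[
 \ex(n,H)=\max_{n_1+\cdots+n_k=n}\Bigl(\sum_{i<j}n_in_j+\ex(n_1,\cF)\Bigr).
\]
\end{corollary}
\begin{proof}
Regard each member of $\cF$ as an obstruction whose vertices are all terminals and form one block. Add the obstruction consisting of two disjoint edges, which form its two blocks. A colored graph avoids these obstructions exactly when at most one color class spans an edge and that class is $\cF$-free. The star makes this set of obstructions sparse, and $M_k(n,\cO)$ is the displayed maximum. It is at least $t_2(n,k)$. Increasing a smallest $n_i$ by $1$ increases the expression by at least $n-\lfloor n/k\rfloor=t_2(n+1,k)-t_2(n,k)$. Theorem~\ref{thm:transfer} completes the proof.
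\end{proof}

\section{Certifiable functions as Tur\'an numbers}\label{sec:family}
A \emph{symmetric structure} $A$ consists of a finite set $V$ and relations $R_i\subseteq\binom V{a_i}$, indexed by a fixed finite set. Its \emph{signature} lists the arities $a_i\ge1$ and distinguishes a set $I$ of indices. Its \emph{score} is $\sum_{i\in I}|R_i|$. An isomorphism-closed class $\cK$ of such structures is \emph{local} if, for some $b$, a structure belongs to $\cK$ exactly when all its induced substructures on at most $b$ points do. A class defined by a universal first-order sentence is local. All our classes have members of every order. Let $\sigma(m,\cK)$ be the largest score of a member of order $m$.

We first express a certifiable function as a maximum score, and then turn the score into an edge count. The second step adds a fixed number of roots, which shifts the argument of the function. The first step compensates for this shift without changing the signature.

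\subsection{Computations on symmetric structures}

\begin{lemma}\label{lem:score}
Let $f$ be certifiable and nonnegative. There are a signature and an integer-valued polynomial $P_0$ such that, for every $e\ge1$, some local class $\cK_e$ of this signature satisfies
\[
 \sigma(m,\cK_e)=P_0(m)+f(m+e)\qquad\text{for all large }m.
\]
\end{lemma}
\begin{proof}
Consider a nondeterministic one-tape machine whose input is a string of $m$ ones with its $e$th symbol marked. It guesses $j\ge0$ and tries to certify $j\le f(m+e)$. If it succeeds, it halts with exactly $j$ copies of a special symbol on the tape, and otherwise it halts with none. For a constant $c$ independent of $e$ and all large $m\ge e$, every branch takes fewer than $m^c$ steps.

We use the standard description of such a computation on the ordered set $[m]$; compare~\cite{JS,Fagin}. Index times and cells by $[m]^c$ in lexicographic order. Introduce a $2c$-ary relation for each possible cell content, including the state and chosen transition when the head is present. Let the $c$-ary relation $W$ consist of the cells holding the special symbol at the last time. The lexicographic successor relation is quantifier-free in the successor relation of $[m]$ and the predicates for its first and last elements. A universal sentence $\varphi_e$ in this language states that each cell has one content at each time, that the initial row is correct, that consecutive rows obey the transitions, and that $W$ is as described. Only the condition locating the marked input symbol depends on $e$; it refers to a successor chain of $e$ points starting at the first element. The models of $\varphi_e$ on $[m]$ are the computations, so the maximum of $|W|$ is $f(m+e)$.

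To recover an order from symmetric relations, take unary relations $U,B_1,B_2$, binary relations $O,P$, and relations $M_0,M_1,M_2$ of arity $\ell=c+3$. For $u\in U$ and $v\notin U$, write $u\to v$ if $\{u,v\}\in O$, and $v\to u$ otherwise. Impose the following universal conditions.
\begin{enumerate}[label=(K\arabic*),leftmargin=3em]
\item There is no directed $4$-cycle.
\item Every pair in $P$ has exactly one point in $U$. Each point has at most one incoming and at most one outgoing pair in $P$.
\item Each of $B_1,B_2$ has at most one point. A point of $B_1$ has no incoming pair in $P$, and a point of $B_2$ has no outgoing pair in $P$.
\item Every member of $M_0$ contains a pair of $P$. For $i=1,2$, every member of $M_i$ meets $B_i$.
\end{enumerate}
In a directed cycle of length at least $6$, the arc between the first and fourth points creates a shorter directed cycle. Thus (K1) makes the orientation acyclic, and $P$ is a disjoint union of directed paths.

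Call a structure \emph{ordered} if $P$ is a Hamilton path and $B_1,B_2$ are nonempty. In an ordered structure, $B_1$ and $B_2$ are the ends of the path, and every arc points forward along it. Hence $x$ precedes $y$ exactly when $x\to y$ or $x\to z\to y$ for some $z$. The order is therefore defined by an existential formula, and the successor relation by a quantifier-free one.

Represent each $a$-ary relation $R$ of the computation by symmetric relations $R_\theta$, one for each surjection $\theta\colon[a]\to[j]$ with $j\le a$. For $x_1<\cdots<x_j$, the set $\{x_1,\ldots,x_j\}$ belongs to $R_\theta$ when $R(x_{\theta(1)},\ldots,x_{\theta(a)})$ holds. On ordered structures, both an atom $R(y_1,\ldots,y_a)$ and its negation have existential definitions, obtained by taking a disjunction over the possible order patterns of the arguments. The negation of $\varphi_e$ is consequently equivalent, on ordered structures, to an existential sentence in the symmetric relations. Let (K5) be the negation of that sentence.

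Define $\cK_e$ by (K1)--(K5), with score
\[
 |M_0|+|M_1|+|M_2|+\sum_\theta|W_\theta|.
\]
Every ordered member describes a computation. Conversely, a computation on $[m]$ gives an ordered member, with $U$ the odd numbers and all arcs pointing forward. A path on $m$ points has $\binom{m-\ell+1}\ell$ independent $\ell$-sets. The maximum score of an ordered member is therefore $P_0(m)+f(m+e)$, where
\[
 P_0(m)=\binom m\ell-\binom{m-\ell+1}\ell+2\binom{m-1}{\ell-1}.
\]

In any other member, either some $B_i$ is empty or $P$ is a proper subgraph of an undirected path through all the points. In the first case $M_i$ is empty. In the second, $M_0$ omits all the $\Omega(m^{\ell-2})$ sets whose only edge of that path is a fixed missing one. The first three terms of the score then sum to at most $P_0(m)-\Omega(m^{c+1})$, while the last is at most $m^c$. For large $m$, such a member is not optimal.
\end{proof}

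\subsection{Root codes}
A \emph{sunflower} with \emph{kernel} $K$ is a set of edges containing $K$ whose remainders, called \emph{petals}, are pairwise disjoint. We also use Gottlieb's theorem~\cite{Gottlieb} on the rank of inclusion matrices, in the following form. If $j\le d\le|Y|-j$, then a real function on $\binom Yj$ is determined by its sums over $\binom Xj$ for $X\in\binom Yd$.

\begin{proposition}\label{prop:codes}
For every signature there are integers $s,d\ge2$ with the following property. For every local class $\cK$ of that signature with members of every order, one can construct a finite family $\cL$ of $s$-graphs such that
\[
 \ex(m+s,\cL)=2\binom md+\sigma(m,\cK)\qquad\text{for all large }m.
\]
\end{proposition}
\begin{proof}
Let $a$ be the largest arity and put $d=2a+1$. Take pairwise disjoint sets $D_*$ and $D_\tau$ of size $d$, where $\tau$ ranges over all isomorphism types of $d$-point structures of the signature. For each $i\in I$, take a further disjoint set $C_i$ of size $a_i$. Their union $Z$ is the set of \emph{roots}, and $s=|Z|$. These choices do not depend on $\cK$.

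For a structure $A$ on a set $V$ disjoint from $Z$, let $G(A)$ be the $s$-graph on $Z\cup V$ with edges
\[
\begin{array}{ll}
 (Z\setminus D_*)\cup X&\text{for }X\in\binom Vd,\\[2pt]
 (Z\setminus D_\tau)\cup X&\text{for }X\in\binom Vd\text{ such that }A[X]\text{ has type }\tau,\\[2pt]
 (Z\setminus C_i)\cup X&\text{for }i\in I\text{ and }X\in R_i.
\end{array}
\]
We call these \emph{neutral}, \emph{type}, and \emph{score} edges. Let $b\ge1$ witness that $\cK$ is local, and set
\[
 N_0=s+2^b(d+a),\qquad N=2s(s+1)+s!\,N_0.
\]
Let $\cL$ consist of the $s$-graphs on at most $N$ vertices that embed in no $G(A)$ with $A\in\cK$. It suffices to test structures on at most $N$ points, so $\cL$ is computable. Every member has an edge. The $s$-graphs $G(A)$ give the required lower bound.

Now let $G$ be $\cL$-free, with $n=m+s$ vertices and at least $2\binom md$ edges, where $m$ is large. We identify its roots and then decode a member of $\cK$.

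\begin{claim}\label{clm:roots}
We can identify $Z$ with a subset of $V(G)$ so that, for every $Y\subseteq V(G)\setminus Z$ with $|Y|\le N_0$, some $A_Y\in\cK$ on $Y$ satisfies $G[Z\cup Y]\subseteq G(A_Y)$.
\end{claim}
\begin{proof}
Call a sunflower \emph{wide} if it has $s+1$ petals and a kernel of size at most $s-d$. An $s$-graph with no wide sunflower has $O(n^{d-1})$ edges. Indeed, if $|K|\le s-d$, a maximal sunflower with kernel $K$ shows that every edge containing $K$ contains one of at most $s^2$ further vertices. Applying this $s-d+1$ times, starting with $K=\varnothing$, gives the bound.

In $G(A)$, some petal of a wide sunflower avoids $Z$. The corresponding edge contains at least $s-d$ roots, all in the kernel. The kernel is therefore $Z\setminus D_*$ or some $Z\setminus D_\tau$.

Choose a wide sunflower in $G$, with kernel $K_1$. It embeds in some $G(A)$, so $|K_1|=s-d$. At most $\binom nd$ edges contain $K_1$, and the other $\Omega(n^d)$ edges contain a wide sunflower with kernel $K_2\ne K_1$. Let $J$ be the union of the two sunflowers and put $Z'=K_1\cup K_2$. Since the sets $D_*,D_\tau$ are disjoint, every embedding of $J$ in any $G(A)$ maps $Z'$ onto $Z$.

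Suppose that each of the $s!$ bijections $\pi\colon Z'\to Z$ fails the assertion on some set $Y_\pi$. The subgraph induced by $V(J)$ and all the $Y_\pi$ has at most $N$ vertices, so it embeds in $G(A)$ for some $A\in\cK$. The embedding restricts to a bijection $\pi\colon Z'\to Z$. Pulling $A$ back to $Y_\pi$ contradicts the choice of that set.
\end{proof}

Put $V=V(G)\setminus Z$. By the claim, every edge of $G$ has one of the three displayed forms, and each $d$-subset of $V$ supports at most one neutral edge and at most one type edge. There are $O(m^a)$ score edges. Since $|G|\ge2\binom md$, only $O(m^a)$ of the $d$-subsets have no type edge.

Call a set $Y\in\binom V{d+a}$ \emph{full} if each of its $d$-subsets has a type edge. Every set $X\subseteq V$ with $|X|\le a$ lies in a full set. To see this, extend $X$ by random points to a set of size $d+a$. Each of its boundedly many $d$-subsets contains at least $a+1$ random points, and so lacks a type edge with probability $O(m^a/m^{a+1})$.

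If $Y$ is full, the structure $A_Y$ is unique. Indeed, the type edges determine $|R_i\cap\binom X{a_i}|$ for every $X\in\binom Yd$, and these numbers determine $R_i$ on $Y$ by Gottlieb's theorem. In particular,
\begin{equation}\label{eq:restrict}
 A_{Y'}[Y]=A_Y\qquad\text{whenever $Y$ is full, $Y\subseteq Y'$ and $|Y'|\le N_0$.}
\end{equation}

Define a structure $A$ on $V$ by putting an $a_i$-set $X$ in $R_i$ when it belongs to that relation in $A_Y$, for a full set $Y\supseteq X$. Applying \eqref{eq:restrict} to the union of two full sets shows that the choice of $Y$ is irrelevant. Given $B\subseteq V$ with $|B|\le b$, choose a full superset of each subset of $B$ of size at most $a$, and let $Y'$ be their union. By \eqref{eq:restrict}, we have $A[B]=A_{Y'}[B]\in\cK$. Thus $A\in\cK$. Every score edge of $G$ is a score edge of $G(A)$, and therefore $|G|\le2\binom md+\sigma(m,\cK)$.
\end{proof}

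\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tur\'an functions of finite families are certifiable, so each of (ii) and (iii) implies (i).

Suppose that $f$ is certifiable. After adding a power of $n$ and changing finitely many values, we may assume that $f\ge0$. Take the signature and polynomial $P_0$ of Lemma~\ref{lem:score}, and then the integers $s,d$ of Proposition~\ref{prop:codes}. Applying that proposition to $\cK_s$ gives
\[
 \ex(n,\cL)=2\binom{n-s}d+P_0(n-s)+f(n)
\]
for all large $n$. This proves (ii).

For (iii), apply (ii) to the certifiable function $n\mapsto f(n+2)$, obtaining $\ex(n,\cL)=P(n)+f(n+2)$ for a family of $s$-graphs. Theorem~\ref{thm:link} gives a single $(s+2)$-graph $F$ with
\[
 \ex(n,F)=t_{s+2}(n,k)+P(n-2)+f(n)
\]
for all large $n$. The function $t_{s+2}(n,k)$ is a polynomial on each residue class modulo $k$. Every step of the construction is effective.
\end{proof}

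\section{A single forbidden graph}\label{sec:graph}
By Corollary~\ref{cor:graphtransfer}, it is enough to control the Tur\'an number of a finite family that includes a star. We construct a family for which a $4$-regular free graph of a prescribed order exists exactly when a computation accepts.

\subsection{Grids with one mark}
A \emph{grid} is a finite nonempty set $X$ with two commuting permutations $E,N$ and a labeling by a finite alphabet. We think of $E$ and $N$ as steps east and north. A \emph{local rule} lists the allowed patterns of labels on the points $E^iN^jz$, for $|i|,|j|$ at most a fixed constant. A grid is \emph{legal} if it obeys the rule at every $z$.

\begin{lemma}\label{lem:grid}
Let $S\in\NE$. One can construct an integer $c\ge1$, a local rule, and a set of labels called \emph{marks}, each designated good or bad, with the following properties.
\begin{enumerate}
\item Every legal grid has a marked point.
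\item For every $w\ge2$, some legal grid has $w^3$ points and exactly one marked point.
\item For all large $n$, we have $n\in S$ if and only if some legal grid has $n^{3c}$ points and exactly one marked point, and its mark is good.
\end{enumerate}
\end{lemma}
\begin{proof}
The labels have three layers.

\emph{The clock.} Each point carries bits $\omega,\alpha,\beta,u,v$. A point is a \emph{wall} if $\omega=1$, and is marked if $\omega=\beta=1$. The conditions are as follows.
\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
\item We have $\omega(Nz)=\omega(z)$, $\alpha(Ez)=\alpha(z)$, $\beta(Ez)=\beta(z)$, and $\beta(z)\le v(z)$.
\item If $Ez$ is a wall, then $\alpha(z)=u(z)$ and $\beta(z)=u(z)v(z)$.
\item If $z$ is a wall, then $u(z)=v(z)=1$. Otherwise
\[
 \bigl(u(Nz),v(Nz)\bigr)=
 \begin{cases}
 (0,0)&\text{if }\beta(z)=1,\\
 \bigl(0,v(E^{-1}z)\bigr)&\text{if }\alpha(z)=1,\ \beta(z)=0,\\
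 \bigl(u(E^{-1}z),v(z)\bigr)&\text{if }\alpha(z)=\beta(z)=0.
 \end{cases}
\]
\end{enumerate}
The \emph{standard clock} has points $(x,y)\in\mathbb Z_w\times\mathbb Z_{w^2}$. Writing $y=y_1w+y_0$ with $0\le x,y_0,y_1<w$, its bits are
\[
 \omega=\mathbf 1_{x=0},\quad u=\mathbf 1_{x\le y_0},\quad v=\mathbf 1_{x\le y_1},\quad
 \alpha=\mathbf 1_{y_0=w-1},\quad\beta=\mathbf 1_{y=w^2-1}.
\]
It satisfies (C1)--(C3) and has exactly one marked point.

\emph{The aperiodic layer.} By Berger's theorem~\cite{Berger}, there is a finite set of Wang tiles that tiles the plane but has no doubly periodic tiling. Each point carries one of these tiles. The tiles at $z$ and $Ez$ must match unless $Ez$ is a wall, and those at $z$ and $Nz$ must match unless $\beta(z)=1$.

\emph{The computation.} We use a nondeterministic one-tape machine that starts on a blank tape of $w$ cells, recognizes its two ends, and never leaves it. It counts the cells in binary, carrying the counter along with the head, in $O(w\log w)$ steps. It then guesses $n$, checks that $w=n^c$, and runs the verifier for $n\in S$. On success it returns to the first cell and idles in an accepting state. On failure, or if it runs out of space, it idles in a rejecting state. Choose $c$ so that the verifier needs at most $\sqrt w$ steps for large $w=n^c$. For large $n$, the machine can then be at the first cell in its accepting state after $w^2-1$ steps exactly when $n\in S$.

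Each point carries a tape symbol and possibly the head, with its state and chosen transition. A tape extends eastward from a wall up to the point before the next wall. If $\beta(z)=1$, then $Nz$ is blank, and carries the head exactly when it is a wall, in which case the state is initial. If $\beta(z)=0$, the content at $Nz$ follows from the preceding row by the chosen transition. These are local conditions. A mark is good when its point carries the head in the accepting state.

For (ii), combine the standard clock with a $w\times w^2$ portion of a tiling of the plane and any run of the machine.

For (i), pull an orbit of a legal grid back to a doubly periodic labeling of $\mathbb Z^2$. Suppose first that there is no wall. If some row has $\beta=1$, then $v=1$ throughout that row, whereas (C3) gives $v=0$ in all later rows. This contradicts periodicity. Thus $\beta=0$ everywhere, and the aperiodic layer is a doubly periodic tiling, which is also impossible.

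We may therefore take consecutive wall columns $x=0$ and $x=w$. In the strip $0\le x<w$, each row with $\alpha=0$ lengthens the initial segment of ones in $u$. By (C2), rows with $\alpha=1$ occur infinitely often. As long as $\beta=0$, each of them lengthens the initial segment of ones in $v$, and the other rows preserve $v$. Some row therefore has $\beta=1$, and it contains a marked point. This proves (i), and shows that every orbit contains a marked point. After a row with $\beta=1$, conditions (C1)--(C3) force the bits of the standard clock on the strip. In particular, the next such row comes exactly $w^2$ steps later.

Suppose now that $z$ is the only marked point. The grid is a single orbit. Both $E^wz$ and $N^{w^2}z$ are marked, so they equal $z$. The positions of the walls and of the rows with $\beta=1$ show that the stabilizer of $z$ is exactly $w\mathbb Z\times w^2\mathbb Z$. Hence the grid has $w^3$ points and records a run of $w^2-1$ steps on $w$ cells. Its mark is good exactly when that run ends at the first cell in the accepting state. Together with the construction for (ii), this proves (iii).
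\end{proof}

\subsection{Regular graphs}
For $j\ge7$, the \emph{bead} $B_j$ is obtained from the square of the cycle $C_j$ by deleting one edge joining vertices at distance $2$ on the cycle. These two vertices are its \emph{ends}. They have degree $3$, and the other vertices have degree $4$. The bead is connected, and each of its edges lies in a triangle.

No bead is a subgraph of a larger bead. Otherwise a proper nonempty vertex set in the square of a cycle would be left by at most $2$ edges. But some cycle edge leaves this set, and each of the two triangles on that edge supplies a further leaving edge.

\begin{proposition}\label{prop:regular}
For $S\in\NE$, one can construct positive integers $C,c$ and a finite family $\cF$ of graphs without isolated vertices, including $K_{1,4+1}$, such that
\[
 \ex(m,\cF)=2m-1+\mathbf 1_S(n)\qquad\text{for }m=Cn^{3c}\text{ and all large }n.
\]
\end{proposition}
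\begin{proof}
Take the rule of Lemma~\ref{lem:grid}. Choose $A\ge7$ and identify the labels with distinct numbers in $\{1,\ldots,A-1\}$. For $0\le\ell<A$, an \emph{$\ell$-cable} from $z$ to $z'$ consists of new copies of $B_{A+\ell}$ and $B_{3A-\ell}$ and three connecting edges. These join $z$ to an end of the first bead, its other end to an end of the second bead, and the remaining end to $z'$. The bead sizes determine both $\ell$ and the direction of the cable.

Given a grid $X$, add a $0$-cable from each $z$ to $Nz$, and an $\ell$-cable from $z$ to $Ez$, where $\ell$ is the label of $z$. The result $G(X)$ is a simple $4$-regular graph with $C|X|$ vertices, where $C=8A+1$. No connecting edge lies in a triangle. Consequently, the only copies of beads in $G(X)$ are those inserted in the construction.

Call a $4$-regular graph \emph{valid} if it is isomorphic to $G(X)$ for a legal grid $X$. Validity can be tested locally. The points of $X$ must be the vertices in no triangle, and the beads must be the components formed by the edges in triangles. One checks that each such component is a bead in a cable between two points, that each point has one incoming and one outgoing cable for each of $E,N$, that $ENz=NEz$, and that the labels obey the rule. Each check involves a bounded distance.

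More precisely, let the \emph{$R$-neighborhood} of a vertex be the rooted graph formed by the edges having an endpoint at distance less than $R$ from it. We can compute $R$ and a list of admissible rooted graphs such that a nonempty $4$-regular graph is valid exactly when all its $R$-neighborhoods are admissible. Let $\cF$ consist of the following graphs.
\begin{enumerate}[label=(\alph*)]
\item The star $K_{1,5}$.
\item Every inadmissible rooted graph of maximum degree at most $4$ that is the $R$-neighborhood of its root, and in which all vertices at distance less than $R$ from the root have degree $4$. We forget the root.
\item The bead $B_{A+\ell}$, for each bad mark $\ell$.
\item The disjoint union of $B_{A+\ell}$ and $B_{A+\ell'}$, for any marks $\ell,\ell'$, possibly equal.
\end{enumerate}
A copy of a graph from (b) in a $4$-regular graph is the entire $R$-neighborhood of its root. A $4$-regular graph therefore avoids (b) exactly when it is valid.

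By (a), we have $\ex(m,\cF)\le2m$, with equality exactly when some $4$-regular graph of order $m$ is $\cF$-free. By (b)--(d) and Lemma~\ref{lem:grid}(i), these are the graphs $G(X)$ for which $X$ is legal and has exactly one marked point, with a good mark. For $m=Cn^{3c}$, Lemma~\ref{lem:grid}(iii) shows that such a graph exists exactly when $n\in S$.

In every case, Lemma~\ref{lem:grid}(ii) supplies a valid graph of order $m$ with just one bead representing a mark. Deleting one edge of that bead gives an $\cF$-free graph with $2m-1$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
If the stated identity holds, then, for large $n$, membership in $S$ is certified by an $H$-free graph with $p(n)$ vertices and $q(n)+1$ edges. Thus $S\in\NE$.

Conversely, take $C,c,\cF$ from Proposition~\ref{prop:regular}, and $k,H$ from Corollary~\ref{cor:graphtransfer}. Put $m=Cn^{3c}$ and $p=p(n)=k(m-2)+2$. For a partition $p=n_1+\cdots+n_k$, let $x_1=n_1-m$ and $x_i=n_i-(m-2)$ for $i\ge2$. Then $\sum_ix_i=0$, and expansion gives
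\[
 \sum_{i<j}n_in_j+\ex(n_1,\cF)
 =\binom p2-k\binom{m-2}2+3-\frac12\sum_ix_i^2-\bigl(2n_1-\ex(n_1,\cF)\bigr).
\]
Both subtracted quantities at the end are nonnegative. If some $x_i\ne0$, the first is at least $1$. If all $x_i=0$, the second equals $1-\mathbf 1_S(n)$. Hence $\ex(p(n),H)=q(n)+\mathbf 1_S(n)$ for all large $n$, where
\[
 q(n)=\binom{p(n)}2-k\binom{Cn^{3c}-2}2+2.\qedhere
\]
\end{proof}

\section{Computational consequences and logical independence}\label{sec:consequences}
Recall that $\NEXP$ is nondeterministic time $2^{\ell^{O(1)}}$ on inputs of length $\ell$, with completeness under polynomial-time many-one reductions. A relation is $\Sigma^0_2$ if it has the form $\exists u\,\forall v\,R$ with $R$ decidable. Completeness for this class refers to computable many-one reductions.

\begin{proof}[Proof of Theorem~\ref{thm:consequences}]
For (i), padding gives an $\NEXP$-complete set $S_0\in\NE$. The time hierarchy theorem~\cite{HS} gives a set $S_1$ decidable in time polynomial in $n$ but not in time $O(n)$. Apply Theorem~\ref{thm:graph} to
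\[
 S=\{2n:n\in S_0\}\cup\{2n+1:n\in S_1\}.
\]
Apart from finitely many inputs, $n\in S$ exactly when $\ex(p(n),H)\ge q(n)+1$. This is a polynomial-time reduction, and the problem belongs to $\NEXP$ because one can guess the graph. For a sufficiently small $\varepsilon>0$, an algorithm computing $\ex(n,H)$ in time $O(n^\varepsilon)$ would decide $S_1$ in time $O(n)$, which is impossible.

For (ii), both assertions have the form $\exists n_0\,\forall n\ge n_0$ followed by a decidable condition. Let $S_e$ be the set of steps at which the $e$th enumeration program outputs a number it has not output before. This set is decidable in time polynomial in $n$, uniformly in $e$. The indices $e$ for which it is finite form a $\Sigma^0_2$-complete set~\cite{Soare}. Apply Theorem~\ref{thm:graph} to $S_e$, or Theorem~\ref{thm:main} to $\mathbf 1_{S_e}$. The resulting formula $\ex(p(n),H)=q(n)$, or $\ex(n,F)=Q(n)$, holds for all large $n$ exactly when $S_e$ is finite. This proves completeness.

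Suppose that an algorithm returned a valid threshold on every true instance. An instance would then be true exactly when the algorithm halts on it and there is no counterexample beyond the output. This is the conjunction of a $\Sigma^0_1$ and a $\Pi^0_1$ condition, and cannot be $\Sigma^0_2$-complete.

For (iii), Rosser's theorem~\cite{Rosser} gives a true sentence $\rho=\forall u\,R(u)$, with $R$ primitive recursive, that is independent of the given theory. As in~\cite{LL}, we apply our construction to the search for a counterexample. Let $S$ be the set of $n$ for which this search succeeds within $n$ steps. Then $S$ is empty if $\rho$ holds and cofinite otherwise. Theorems~\ref{thm:main} and~\ref{thm:graph}, including the correctness of their constructions, are theorems of ZFC. Hence ZFC proves that each formula obtained from $S$ as in (ii) is equivalent to $\rho$. These formulas are true and independent of the theory.

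For (iv), pairs $(n,j)$ with $0\le j\le\binom n2$ can be coded by integers between $n$ and a fixed power of $n$. The codes of the pairs with $\ex(n,H)>j$ form a set in $\NE$. If $\NE$ is closed under complementation, the inequalities $\ex(n,H)\le j$ therefore have the required certificates. Conversely, suppose that they have such certificates for every $H$, and let $S\in\NE$. With $H,p,q$ as in Theorem~\ref{thm:graph}, a large $n$ lies outside $S$ exactly when $\ex(p(n),H)\le q(n)$. Thus the complement of $S$ belongs to $\NE$.
\end{proof}

\end{document}
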